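\documentclass{amsart}
\usepackage{amssymb, amsmath, amsfonts, amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\KM}{\mathsf{K}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Corollary}[theorem]{Corollary}

\title{A criterion for finite generation of upper cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a full rank upper cluster algebra over a field of characteristic zero is finitely generated if and only if one of its elements contains a Laurent monomial in which every mutable variable has negative exponent. For three mutable variables we give a numerical criterion, valid with or without full rank. It follows that an infinitely generated example without coefficients exists with four variables, and not with fewer.
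\end{abstract}

\maketitle

Fix a skew-symmetrizable $n \times n$ integer matrix $B=(b_{ik})$, a domain $A$, and nonzero coefficients $a_1^{\pm}, \ldots, a_n^{\pm} \in A$. Put
\[ P_k = a_k^+ \prod_{b_{ik}>0} x_i^{b_{ik}} + a_k^- \prod_{b_{ik}<0} x_i^{-b_{ik}}, \qquad x'_k = \frac{P_k}{x_k}, \qquad y_k = \frac{a_k^+}{a_k^-}. \]
We assume $P_k \neq 0$. Write $L_0 = A[x_1^{\pm}, \ldots, x_n^{\pm}]$, write $L_k$ for the Laurent polynomial ring in which $x'_k$ replaces $x_k$, and set
\[ \cU = L_0 \cap L_1 \cap \cdots \cap L_n . \]

The coefficients are \emph{generic} if $y^u = \prod y_k^{u_k} \neq 1$ for every nonzero $u \in \ZZ^n$ with $Bu=0$. The data are \emph{geometric} if $A = K[x_{n+1}^{\pm}, \ldots, x_N^{\pm}]$, where $K$ is a field of characteristic zero and $N \geq n$, and the $a_k^{\pm}$ are units. An \emph{exponent} of $\cU$ is a vector $m \in \ZZ^n$ such that $x^m$ occurs in some element of $\cU \subseteq L_0$. Let $\sigma \subseteq \RR^n$ be the convex cone spanned by the exponents.

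Speyer~\cite{Speyer} proved that $\cU$ is not finitely generated when the coefficients are generic and $B = \left( \begin{smallmatrix} 0 & 3 & -3 \\ -3 & 0 & 3 \\ 3 & -3 & 0 \end{smallmatrix} \right)$. We prove the following two theorems.

\begin{theorem} \label{main}
For geometric data with generic coefficients, the following are equivalent.
\begin{enumerate}
\item[(a)] $\cU$ is a finitely generated $A$-algebra.
\item[(b)] $\cU$ has an exponent all of whose entries are negative.
\item[(c)] $\sigma = \RR^n$.
\end{enumerate}
When they hold, $\Spec \cU$ is Gorenstein with canonical, hence rational, singularities. For generic coefficients in any domain $A$ of characteristic zero, {\rm (a)} still implies {\rm (b)} and {\rm (c)}.
\end{theorem}

A $3 \times 3$ matrix $B$ is \emph{cyclic} if $b_{12}$, $b_{23}$, $b_{31}$ are nonzero and of the same sign. We then put
\[ S = \frac{|b_{12} b_{21}| + |b_{23} b_{32}| + |b_{31} b_{13}|}{|b_{12} b_{23} b_{31}|} . \]

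\begin{theorem} \label{rank3}
Let $n=3$ and let $B$ be cyclic. If $S \leq 1$ and the coefficients are generic, then $\cU$ is not Noetherian, whatever the domain $A$. For geometric data, $\cU$ is finitely generated in all other cases.
\end{theorem}

Speyer's matrix lies on the boundary $S=1$, and Theorem~\ref{rank3} shows that his genericity hypothesis cannot be weakened for geometric data.

For a seed of geometric type, with frozen variables inverted, $\cU$ is the upper bound of Berenstein, Fomin and Zelevinsky. Genericity then says that the extended exchange matrix has full rank, in which case $\cU$ is the upper cluster algebra \cite[Corollary 1.9]{CA3}. So Theorem~\ref{main} answers \cite[Problem 1.27]{CA3}, which asks when an upper cluster algebra is finitely generated, for full rank over a field of characteristic zero. The main point is that (a) implies (b). For the converse, closely related sufficient conditions are due to Gross, Hacking, Keel and Kontsevich~\cite{GHKK} and to Fei~\cite{Fei}. The closing remarks say more about earlier work, and about what we do not prove.

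For $f \in L_0$, write $f = \sum_r f_{k,r} \, x_k^{-r}$ with $f_{k,r}$ independent of $x_k$. Substituting $x_k = P_k/x'_k$, as in \cite[Lemma 1]{Speyer}, gives
\begin{equation} \label{div}
f \in L_k \iff P_k^r \text{ divides } f_{k,r} \text{ for all } r>0 .
\end{equation}
Thus $\cU$ contains every $x_k$ and $x'_k$, and $L_0 \cap L_k$ is generated by $x_k$, $x'_k$ and the $x_i^{\pm}$ with $i \neq k$. Also, forming $\cU$ commutes with flat extension of the domain $A$, and such an extension does not change the set of exponents. So we may pass to $\Frac(A)$ in order to compute $\sigma$, or to show that $\cU$ is not finitely generated or not Noetherian. Geometric data are defined over a finitely generated subfield of $K$, so for them we may assume $K = \CC$.

For a primitive $v \in \ZZ^n$, let $\nu_v$ be the monomial valuation
\[ \nu_v \Big( \sum c_m x^m \Big) = \min \{ v \cdot m : c_m \neq 0 \} \qquad (c_m \in A). \]
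It is nonnegative on $\cU$ exactly when $v$ lies in the dual cone $\Sigma = \sigma^{\vee}$. Since $x_k \in \cU$, we have $\Sigma \subseteq \RR_{\geq 0}^n$.

\begin{Lemma} \label{tori}
Let $A = K[x_{n+1}^{\pm}, \ldots, x_N^{\pm}]$ for some field $K$, and let $R \subseteq \cU$ be a finitely generated $A$-subalgebra containing every $x_k$ and $x'_k$. Put $\Omega = d\log x_1 \wedge \cdots \wedge d\log x_N$.
\begin{enumerate}
\item The tori $T_k = \Spec L_k$, for $0 \leq k \leq n$, are open in $\Spec R$. Their union $V^{\circ}$ has ring of functions $\cU$, and $\Omega$ has no zeroes or poles on it.
\item If $R = \cU$, then $V^{\circ}$ meets every prime divisor of $\Spec R$.
\item If $K = \CC$, then $\Omega$ has at worst a simple pole along any prime divisor $E$ over $\Spec R$. It has a pole exactly when $\ord_E$ is some $\nu_v$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Inverting the variables of the $k$th cluster in $R$ gives $L_k$. Since $P_k$ does not involve $x_k$, the form $\Omega$ is, up to sign, the standard volume form of each $T_k$. This proves (1).

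The ring $\cU$ is normal. So, if $R=\cU$, each prime divisor is the only pole of some rational function, by approximation in Krull domains. If the divisor missed $V^{\circ}$, that function would lie in $\cU$, which is absurd. This proves (2).

The volume form of a torus has at worst simple poles, and has poles exactly along the toric divisors \cite[Lemma 1.8]{GHK}. A monomial valuation which is nonnegative on $R$ vanishes on the units $x_{n+1}, \ldots, x_N$. This proves (3).
\end{proof}

\begin{Lemma} \label{sufficient}
Take geometric data over $\CC$, not necessarily generic, and suppose that $\sigma$ is a polyhedral cone. Then $\cU$ is a quotient of a log canonical ring
\[ \bigoplus_{m \geq 0} H^0 \big( Y, \, 2m(K_Y + \Delta + \tfrac12 \Theta) \big), \]
where $Y$ is smooth, $Y$ is projective and birational over an affine variety, and $\Delta + \Theta$ is a reduced simple normal crossings divisor. If $\sigma = \RR^n$, then $\cU$ is finitely generated.
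\end{Lemma}

\begin{proof}
Choose $R$ as in Lemma~\ref{tori}, large enough that the exponents of its elements span $\sigma$. Let $Y \to \Spec R$ be a projective resolution which is an isomorphism over $V^{\circ}$, such that $Y \setminus V^{\circ}$ is a simple normal crossings divisor. Write this divisor as $\Delta + \Theta$, where $\Delta$ is the polar divisor of $\Omega$.

Each component of $\Delta$ gives a valuation $\nu_v$ which is nonnegative on $R$, so that $v \in \Sigma$. Hence the elements of $\cU$ have no poles along $\Delta$, and $\cU = \cO(Y \setminus \Theta)$. If we take $K_Y = \operatorname{div} \Omega$, then $K_Y + \Delta + \frac12 \Theta$ is effective, with support exactly $\Theta$. Viewing sections as rational functions therefore maps the displayed ring onto $\cU$.

If $\sigma = \RR^n$, then $\Sigma = \{0\}$, so $\Delta=0$ and the pair $(Y, \frac12 \Theta)$ is klt. The log canonical ring of a klt pair which is projective and birational over an affine variety is finitely generated \cite[Theorem 1.2]{BCHM}.
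\end{proof}

The obstruction to finite generation will come from Milnor $K$-theory. Write $\KM_r(\cF)$ for the $r$th Milnor $K$-group of a field $\cF$, \emph{tensored with $\QQ$}. Thus an element of $\cF^{\times}$ is trivial in $\KM_1(\cF)$ exactly when it is a root of unity. A discrete valuation $\nu$ with residue field $k(\nu)$ has a residue map $\partial_{\nu}: \KM_r(\cF) \to \KM_{r-1}(k(\nu))$, determined by
\[ \partial_{\nu} \{ u_1, \ldots, u_{r-1}, f \} = \nu(f) \{ \bar{u}_1, \ldots, \bar{u}_{r-1} \} \qquad \text{for units } u_i . \]
Let $X$ be an integral scheme, essentially of finite type over a field. For a prime divisor $\Gamma \subset X$, let $\partial_{\Gamma}$ be the sum of the norms of the residues at the points of the normalization above $\Gamma$. A class is \emph{unramified on $X$} if it is killed by every $\partial_{\Gamma}$. We use three standard facts \cite[\S\S 2, 4, 8]{Rost}.
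\begin{itemize}
\item[(K1)] For each $\Xi \subset X$ of codimension two, $\sum_{\Gamma \supset \Xi} \partial_{\Xi} \partial_{\Gamma} = 0$.
\item[(K2)] For a finite surjection $X' \to X$, the norm maps $\mathrm{N}$ satisfy $\partial_{\Gamma} \circ \mathrm{N} = \sum_{\Gamma' \mapsto \Gamma} \mathrm{N} \circ \partial_{\Gamma'}$.
\item[(K3)] A class which is unramified on affine space over a field $\kappa$ comes from $\KM_r(\kappa)$.
\end{itemize}
The next lemma is a local form of Weil reciprocity. It holds in every characteristic.

\begin{Lemma} \label{reciprocity}
Let $\cO$ be a normal local domain, essentially of finite type over a field, with fraction field $\cF$ and residue field $\kappa$. Let $\nu : \cF^{\times} \twoheadrightarrow \ZZ$ be a valuation centered at the maximal ideal, and put $\mathfrak{a}_d = \{ f \in \cO : \nu(f) \geq d \}$. Suppose that the Rees algebra $\cR = \bigoplus_{d \in \ZZ} \mathfrak{a}_d s^{-d}$ is finitely generated over $\cO$. If $W \in \KM_2(\cF)$ is unramified on $\Spec \cO$, and $\partial_{\nu} W$ is the class of an element $\tau \in \kappa^{\times}$, then $\tau$ is a root of unity.
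\end{Lemma}

\begin{proof}
We first specialize $W$ to $G = \cR/s\cR = \bigoplus_{d \geq 0} \mathfrak{a}_d/\mathfrak{a}_{d+1}$. This is a finitely generated graded domain with $G_0 = \kappa$. The prime $s \cR$ defines the valuation $\tilde{\nu}(\sum f_j s^j) = \min (\nu(f_j)+j)$ of $\cF(s)$. If $\varpi$ is a uniformizer for $\nu$ and $\xi$ is the residue of $\varpi/s$, then $\Frac(G) = k(\nu)(\xi)$. Here $k(\nu)$ has degree $0$ and $\xi$ has degree $1$.

Write $W = \{u, \varpi\} + W_1$, where $u$ and $W_1$ are rational combinations of symbols of $\nu$-units. The residue of $u$ is the class of $\tau$. Since $\{s,s\}=0$, we have $\{W, s\} = \{u, \varpi/s, s\} + \{W_1, s\}$, and so
\[ W_0 := \partial_{\tilde{\nu}} \{W,s\} = \{\tau, \xi\} + \overline{W}_1, \qquad \overline{W}_1 \in \KM_2(k(\nu)). \]
All other prime divisors of $\Spec \cR$ are divisors of $\Spec \cO[s^{\pm}]$, on which $\{W,s\}$ is unramified. By (K1), $W_0$ is unramified on $\Spec G$.

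Choose a Noether normalization $\kappa[g_1, \ldots, g_c] \subseteq G$, with the $g_i$ homogeneous of the same degree $q>0$. By (K2) and (K3), the norm $\mathrm{N}(W_0)$ comes from $\KM_2(\kappa)$. Now $k(\nu)$ is a finite extension of $\kappa_1 = \kappa(g_2/g_1, \ldots, g_c/g_1)$, and $g_1 \in k(\nu)^{\times} \xi^q$. So $k(\nu)[\xi]$ is finite over $\kappa_1[g_1]$, and $\xi=0$ is the only point above $g_1=0$. The residue of $W_0$ at $\xi=0$ is $\tau$, and the residue of $\mathrm{N}(W_0)$ at $g_1=0$ is trivial. By (K2), $\mathrm{N}_{k(\nu)/\kappa_1}(\tau) = \tau^{[k(\nu):\kappa_1]}$ is a root of unity.
\end{proof}

Choose positive integers $d_k$ such that the matrix $\omega = (b_{ik} d_k)$ is skew-symmetric. For $v \in \ZZ^n$, put
\[ t_v = \prod_k \hat{y}_k^{\, d_k v_k}, \qquad \text{where} \quad \hat{y}_k = y_k \prod_i x_i^{b_{ik}} . \]
This is a constant times $x^{\omega v}$. If $v$ is primitive, then $\nu_v(t_v) = v \cdot \omega v = 0$, and we write $\bar{t}_v$ for the residue of $t_v$ in $k(\nu_v)$. We apply Lemma~\ref{reciprocity} to the class of Fock and Goncharov~\cite{FG}, adjusted for the coefficients:
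\[ W = \sum_{i<k} \omega_{ik} \{x_i, x_k\} + \sum_k d_k \{y_k, x_k\} . \]

\begin{Lemma} \label{symbol}
Let $A$ be a field, and suppose that $\cU$ is finitely generated. Then $W$ is unramified on $\Spec \cU$, and $\partial_{\nu_v} W = \bar{t}_v$ for every primitive $v$. If the coefficients are generic, then $\bar{t}_v$ is not a root of unity.
\end{Lemma}

\begin{proof}
Let $\nu$ be a discrete valuation which is trivial on $A$, and put $v_k = \nu(x_k)$. Since $\partial_{\nu}\{f,g\}$ is the residue of $f^{\nu(g)} g^{-\nu(f)}$, we find that $\partial_{\nu} W$ is the residue of $t_v$.

Let $\nu$ come from a prime divisor of $\Spec \cU$. If the divisor meets $T_0$, then $v=0$. Otherwise it meets some $T_k$, by Lemma~\ref{tori}. Then $v_i=0$ for $i \neq k$, and $\nu(P_k) = v_k>0$. So $\hat{y}_k$ has residue $-1$, and $t_v$ has residue $\pm 1$. Thus $W$ is unramified.

If $\omega v \neq 0$, then $\bar{t}_v$ is transcendental over $A$. If $\omega v=0$, then $\bar{t}_v = y^u$, where $u = (d_k v_k)_k$ is a nonzero vector with $Bu=0$. Genericity, applied to the multiples of $u$, shows that this is not a root of unity.
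\end{proof}

It remains to find a valuation for which $\bar{t}_v$ is a function on the center, at least after an \'etale base change.

\begin{Lemma} \label{saddle}
Let $A = \CC$, and suppose that $\cU$ is finitely generated and $\sigma \neq \RR^n$. Then there is a primitive $\eta \in \Sigma$ such that $\bar{t}_{\eta}$ is algebraic over the residue field of the center of $\nu_{\eta}$ on $V = \Spec \cU$.
\end{Lemma}

\begin{proof}
The cone $\sigma$ is spanned by the exponents of a set of generators. So $\Sigma$ is a nonzero rational polyhedral cone, spanned by nonzero integer vectors $r_1, \ldots, r_l \in \RR_{\geq 0}^n$. The matrix $(r_i \cdot \omega r_j)$ is skew-symmetric, so the corresponding zero-sum game has value zero. By the minimax theorem there are rational $p_j \geq 0$, not all zero, with $\sum_j (r_i \cdot \omega r_j) p_j \geq 0$ for all $i$. Let $\eta$ be the primitive vector on the ray through $\sum p_j r_j$, and put $t = t_{\eta}$. Then
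\begin{equation} \label{nonneg}
\nu_v(t) = v \cdot \omega \eta \geq 0 \qquad \text{for every primitive } v \in \Sigma .
\end{equation}

By Lemma~\ref{tori}, $K_V = \operatorname{div} \Omega = 0$, the variety $V$ is log canonical, and its divisors of discrepancy $-1$ are the $\nu_v$ with $v \in \Sigma$. Take a dlt modification which extracts $\nu_{\eta}$ \cite[Theorem 1.34 and Corollary 1.38]{Kollar}. This is a projective birational morphism $Y \to V$ with reduced exceptional divisor $\Delta$, such that $(Y, \Delta)$ is dlt, all components of $\Delta$ have discrepancy $-1$, and one component $E$ has $\ord_E = \nu_{\eta}$. As the pair is dlt, $E$ is normal, and $(Y,\Delta)$ has simple normal crossings at the generic points of the intersection of any two components of $\Delta$ \cite[Theorem 4.16]{Kollar}.

We claim that $\ord_{\Gamma} \bar{t} \geq 0$ for every prime divisor $\Gamma$ of $E$. Suppose first that $\Gamma$ lies on no other component of $\Delta$. By Lemma~\ref{symbol}, $E$ is the only divisor through $\Gamma$ along which $W$ can have a residue, and $\partial_E W = \bar{t}$. So (K1) gives $\ord_{\Gamma} \bar{t} = 0$.

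Suppose instead that $\Gamma \subseteq E \cap E'$ for another component $E'$. Let $\mu$ be the valuation centered on $\Gamma$ which is monomial in local equations of $E$ and $E'$, with weights $p$ and $1$. It has discrepancy $-1$, so it is some $\nu_v$ with $v \in \Sigma$. Since $\ord_E t = 0$, we have $\mu(t) = \ord_{\Gamma} \bar{t}$ for large $p$. This is nonnegative by \eqref{nonneg}, which proves the claim.

Thus $\bar{t} \in H^0(E, \cO_E)$. As $E$ is proper over $V$, this ring is finite over the coordinate ring of the image of $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We start with (a) $\Rightarrow$ (c), for which we may assume $A = \CC$. Suppose that (a) holds and (c) fails. Keep the notation of the last proof, and let $z \in V$ be the center of $E$, with residue field $\kappa$. The field $\kappa' = \kappa(\bar{t}) \subseteq \CC(E)$ is finite over $\kappa$. Choose an irreducible affine variety $V'$, \'etale over $V$, with a point $z'$ above $z$ whose residue field is $\kappa'$.

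The inclusion $\kappa' \subseteq \CC(E)$ determines a point of $Y \times_V V'$, with residue field $\CC(E)$, which lies above both $z'$ and the generic point of $E$. It defines a divisorial valuation $\nu'$ over $V'$, centered at $z'$. Because $V' \to V$ is \'etale, $V'$ is log canonical, $\nu'$ has discrepancy $-1$, the class $W$ is unramified on $V'$, and $\partial_{\nu'} W = \bar{t} \in \kappa'$.

A divisor of discrepancy $-1$ over a log canonical variety is the only exceptional divisor of some projective birational morphism for which its negative is relatively ample. This is \cite[Theorem 1]{Moraga}, a consequence of \cite[Theorem 1.1]{Birkar} or \cite[Theorem 1.6]{HX}. Hence the Rees algebra of $\nu'$ is finitely generated. Lemma~\ref{reciprocity}, applied to $\cO_{V',z'}$, says that $\bar{t}$ is a root of unity. This contradicts Lemma~\ref{symbol}.

Next assume (c). A general integer combination $f$ of suitable elements of $\cU$ has the origin in the interior of its Newton polytope. So the Newton polytope of $g = x_1 \cdots x_n f^p$ contains the origin for large $p$. In characteristic zero, a Laurent polynomial with this property has a positive power with nonzero constant term \cite{DvdK}. If $g^q$ is such a power, then $(x_1 \cdots x_n)^{-q}$ occurs in $f^{pq}$. This gives (b). Conversely, (b) implies (c), since the coordinate vectors are exponents. Lemma~\ref{sufficient} shows that (c) implies (a).

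Finally, under these conditions, Lemma~\ref{tori} shows that $\Spec \cU$ has trivial canonical divisor and no divisor of negative discrepancy. So its singularities are canonical. Canonical singularities are rational and Cohen--Macaulay \cite[Theorems 5.10 and 5.22]{KM}, so $\Spec \cU$ is Gorenstein.
\end{proof}

We turn to Theorem~\ref{rank3}, so $n=3$ and $B$ is cyclic. From here on, $(i,j,k)$ is a cyclic rotation of $(1,2,3)$. After negating $B$ and exchanging $a^+$ with $a^-$ if necessary, $P_i = a_i^+ x_j^{|b_{ji}|} + a_i^- x_k^{|b_{ki}|}$. Since $\det B=0$, there is a primitive vector $w$ of positive integers such that each $P_i$ is homogeneous for $\deg x_i = w_i$. This grades $\cU$. Put $\delta_i = \deg P_i$. Then $|b_{ji}| = \delta_i/w_j$ and $|b_{ki}| = \delta_i/w_k$, so
\[ S = \frac{w_1}{\delta_1} + \frac{w_2}{\delta_2} + \frac{w_3}{\delta_3} . \]
Moreover, $Be=0$ if and only if $\delta_1 e_1 = \delta_2 e_2 = \delta_3 e_3$. Call such an $e \in \ZZ_{>0}^3$ \emph{balanced}, and call the common value its \emph{level}.

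Let $e$ be balanced of level $\Lambda$. Three polynomials $c_i P_i^{e_i}$ are the restrictions to the planes $x_i=0$ of a single polynomial of degree $\Lambda$ exactly when their pure powers match, that is, when
\begin{equation} \label{match}
c_i (a_i^+)^{e_i} = c_k (a_k^-)^{e_k} \qquad \text{for } i=1,2,3 .
\end{equation}
These equations have a nonzero solution if and only if $y^e=1$. If $y^e=1$ and the $a_i^{\pm}$ are units, there is a solution in units.

\begin{Lemma} \label{positive}
Let $A$ be a field and let $S \leq 1$. Then $\cU$ has no elements of negative degree. If the coefficients are generic, then $\cU_0 = A$.
\end{Lemma}

\begin{proof}
We adapt \cite[Lemma 2]{Speyer}. Write a nonzero homogeneous $f \in \cU$ as $F/x^e$, where $e \in \ZZ^3$ and $F$ is a polynomial of degree $\Lambda$ not divisible by any $x_i$. If $e_i>0$, then $P_i^{e_i}$ divides $F|_{x_i=0}$, by \eqref{div}. So $\delta_i e_i \leq \Lambda$ for all $i$, and
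\[ \deg f = \Lambda - w \cdot e \geq (1-S) \Lambda \geq 0. \]
If $\deg f=0$, then $\delta_i e_i = \Lambda$ for all $i$. Either $\Lambda=0$ and $f$ is constant, or $e$ is balanced and $F$ gives a nonzero solution of \eqref{match}. Genericity excludes the second case.
\end{proof}

\begin{Lemma} \label{lift}
Suppose that the data are geometric.
\begin{enumerate}
\item If $S \leq 1$ and the coefficients are not generic, then $\cU$ contains an element $M = F/x^e$, where $e$ is balanced and $F$ is a polynomial with $F|_{x_i=0} = c_i P_i^{e_i}$ for units $c_i$.
\item If $S>1$, then $\sigma = \RR^3$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We impose the conditions \eqref{div} one layer at a time, in the manner of the Horace method. Let $\epsilon_i$ be the coordinate vectors and let $\one = (1,1,1)$. Fix a degree $\ell$. For $\zeta \in \ZZ_{>0}^3$, let $C_{\zeta}$ be the cokernel of
\[ \big( x^{\one - \zeta} A[x_1,x_2,x_3] \big)_{\ell} \longrightarrow \bigoplus_{i} \bigoplus_{0<r<\zeta_i} \big( A[x_j^{\pm}, x_k^{\pm}]/P_i^r \big)_{\ell + r w_i}, \qquad f \mapsto (f_{i,r}) . \]
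We have $C_{\one}=0$, and there are natural maps $C_{\zeta} \to C_{\zeta'}$ for $\zeta \leq \zeta'$.

Let $e$ be balanced of level $\Lambda$. Call a polynomial $F_0$ of degree $\ell + w \cdot e$ \emph{admissible} if $P_i^{e_i}$ divides $F_0|_{x_i=0}$ for all $i$. The coefficients $(F_0/x^e)_{i,r}$ with $0<r<e_i$ define a class in $C_e$. If $F_0$ is admissible and this class vanishes, then, by \eqref{div}, there is $M \in \cU_{\ell}$ with $x^e M \equiv F_0 \pmod{x_1x_2x_3}$. We say that $F_0$ \emph{lifts}.

We claim that
\begin{equation} \label{step}
C_{\zeta} \to C_{\zeta + \epsilon_i} \text{ is surjective whenever } \delta_i \zeta_i < \ell + w \cdot \zeta .
\end{equation}
Indeed, there is one new summand, and the source for $\zeta + \epsilon_i$ contains $x^{-\zeta} x_j^p x_k^q$ for all $p,q>0$ with $pw_j + qw_k = \ell + w \cdot \zeta$. The Laurent monomials $x_j^p x_k^q$ of this degree, if there are any, form a progression in which $pw_j$ increases by steps of $h_i = \operatorname{lcm}(w_j,w_k)$. Any $\delta_i \zeta_i/h_i$ consecutive ones are a basis modulo $P_i^{\zeta_i}$. The interval $0 < pw_j < \ell + w \cdot \zeta$ contains at least that many, which proves \eqref{step}.

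Now suppose $\zeta \leq e$ and $\zeta \neq e$, and choose $i$ to minimize $\lambda = \delta_i \zeta_i$. Then $\lambda < \Lambda$, so $\zeta + \epsilon_i \leq e$. Also $w \cdot \zeta \geq S \lambda$, with equality only if $\zeta$ is balanced. We use such steps to walk up to $e$.

\emph{The case $S<1$.} Choose $e$ with $y^e=1$, and put $\ell = \Lambda - w \cdot e = (1-S) \Lambda$. Then $\ell + S \lambda > \lambda$ at every step, so $C_e=0$. Hence the polynomial given by a solution of \eqref{match} in units lifts.

\emph{The case $S=1$.} Choose the smallest $e$ with $y^e=1$, and put $\ell=0$. Then \eqref{step} applies unless $\zeta$ is balanced. If $\zeta$ is balanced, then $\zeta + \one \leq e$, and we check that $C_{\zeta} \to C_{\zeta + \one}$ is surjective. For this it is enough that
\[ \big( A[x_1,x_2,x_3]/x_1x_2x_3 \big)_{\lambda} \longrightarrow \bigoplus_i \big( A[x_j^{\pm}, x_k^{\pm}]/P_i^{\zeta_i} \big)_{\lambda} \]
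be surjective. Both sides are free of rank $\sum \lambda/h_i$. Since $y^{\zeta}$ is a root of unity in $K$ other than $1$, the equations \eqref{match} for $\zeta$ show that the map is injective modulo every maximal ideal of $A$. So it is an isomorphism. Again $C_e=0$, and (1) follows.

\emph{The case $S>1$.} We may assume that $A$ is a field. Take $e$ such that $(S-1) \Lambda$ is a multiple of $w_1w_2w_3$. For $\ell=0$, the claim \eqref{step} applies at every step, so $C_e=0$. Multiplying each $P_i^{e_i}$ by a suitable binomial of degree $(S-1)\Lambda$, we obtain an admissible $F_0$ in which each $x_i^{S \Lambda/w_i}$ has coefficient $1$. Its lift has the three exponents $(S \Lambda/w_i) \epsilon_i - e$, and the cone which they span is the plane $w^{\perp}$.

For $\ell = -w_1w_2w_3$, the claim \eqref{step} applies as soon as $(S-1) \lambda > -\ell$. Starting the walk from a fixed large balanced vector, we see that $\dim C_e$ stays bounded as $e$ grows. The multiples of $x_2 x_3 P_1^{e_1}$ in $A[x_2,x_3]$ of degree $\ell + S \Lambda$ are admissible, and they form a space whose dimension tends to infinity. So a nonzero one lifts, and $\cU$ has an element of negative degree. As $x_1$ has positive degree, $\sigma = \RR^3$.
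\end{proof}

\begin{Lemma} \label{normalization}
For $M$ as in Lemma~\ref{lift}{\rm (1)}, $\cU$ is the normalization $R$ of $A[x_1,x_2,x_3,M]$.
\end{Lemma}

\begin{proof}
We have $R \subseteq \cU$ because $\cU$ is normal. By \eqref{div}, $M$ is the sum of a polynomial in $x_i$ and a polynomial in $x'_i$, both over $A[x_j^{\pm}, x_k^{\pm}]$. The second has degree $e_i$, and its leading coefficient is the unit $c_i x_j^{-e_j} x_k^{-e_k}$. By integrality, $x'_i \in R[1/x_jx_k]$. Therefore $\cU \subseteq L_0 \cap L_i \subseteq R[1/x_jx_k]$.

The relation $x^e M = F$ shows that wherever two of the $x_i$ vanish on $\Spec R$, so does the third. This locus is finite over $\Spec A[M]$, so it has codimension at least two. Hence $R$ is the intersection of the three rings $R[1/x_jx_k]$, and so contains $\cU$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rank3}]
Let $S \leq 1$, with generic coefficients. We may assume that $A$ is a field. If $\cU$ were Noetherian, then it would be finitely generated, being nonnegatively graded with $\cU_0 = A$ by Lemma~\ref{positive}. The valuation $\nu_w$ is centered at the maximal ideal $\cU_{>0}$. Its Rees algebra would be generated by $s$ and the elements $f s^{-\deg f}$, where $f$ runs over homogeneous generators of $\cU$. Since the $P_i$ are homogeneous, $\omega w=0$, so $\bar{t}_w \in A^{\times}$. Lemmas~\ref{reciprocity} and~\ref{symbol} now contradict each other.

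For geometric data, the case $S>1$ follows from Lemmas~\ref{lift} and~\ref{sufficient}. The remaining case follows from Lemmas~\ref{lift} and~\ref{normalization}.
\end{proof}

\begin{Corollary} \label{cor}
Consider upper cluster algebras of geometric type over a field of characteristic zero, with $n$ mutable variables and with the frozen variables inverted.
\begin{enumerate}
\item For $n \leq 3$, such an algebra is infinitely generated exactly when $n=3$, the extended exchange matrix has full rank, and $B$ is cyclic with $S \leq 1$.
\item For any $n$, a full rank algebra is not Noetherian if $B$ has a cyclic $3 \times 3$ principal submatrix with $S \leq 1$. In particular, the coefficient-free upper cluster algebra of
\[ \left( \begin{smallmatrix} 0 & 3 & -3 & 1 \\ -3 & 0 & 3 & 0 \\ 3 & -3 & 0 & 0 \\ -1 & 0 & 0 & 0 \end{smallmatrix} \right) \]
is not Noetherian, while all coefficient-free ones with $n \leq 3$ are finitely generated.
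\item Fix $n$, and choose a skew-symmetric $B$ uniformly at random with entries in $[-h,h]$. Use principal coefficients or, if $n$ is even, no coefficients. As $h \to \infty$, the probability of finite generation tends to $n!/2^{\binom{n}{2}}$, which is the limiting probability that $B$ is acyclic.
\end{enumerate}
\end{Corollary}

\begin{proof}
If there is an acyclic seed, the upper cluster algebra is finitely generated \cite{Muller1, Muller2}. If $n \leq 3$ and there is none, then $n=3$ and every seed is cyclic, hence coprime, so the upper cluster algebra is $\cU$ by \cite[Corollary 1.7]{CA3}. It is also $\cU$ whenever the rank is full. So (1) follows from Theorem~\ref{rank3}.

For (2), let $J$ index the submatrix. By \eqref{div}, any element of $L_0$, multiplied by a large power of $\prod_{r \notin J} x_r$, lies in $L_r$ for all $r \notin J$. So inverting this product in $\cU$ gives $L_0 \cap \bigcap_{r \in J} L_r$. This is the algebra obtained by freezing the variables outside $J$. It still has full rank, so it is not Noetherian, by Theorem~\ref{rank3}. Hence neither is $\cU$. The displayed matrix has determinant $9$, whereas a $3 \times 3$ exchange matrix is always singular.

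For (3), with probability tending to $1$, all off-diagonal entries exceed $h^{3/4}$ in absolute value, and $\det B \neq 0$ if $n$ is even. For large $h$, every cyclic triangle then has $S \leq 1$. A tournament without cyclic triangles is acyclic, and there are $n!$ of these.
\end{proof}

\textbf{Remark:} Geometrically, $\Sigma$ records the log canonical places of $\Spec \cU$, and Theorem~\ref{main} says that a finitely generated $\cU$ with generic coefficients has none. For $n=3$, the ring $\cU$ consists of sections of line bundles on a blown up weighted projective plane with its boundary removed, as in \cite{Speyer, GHK}. The boundary is negative definite when $S<1$. Speyer's argument, which produces a graded piece of infinite dimension, is not available there: the proof of Lemma~\ref{positive} shows that every graded piece is finite dimensional. The failure of finite generation resembles Zariski's example~\cite{Zariski} of a line bundle whose restriction to a contractible curve is not torsion.

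\textbf{Remark:} Gross, Hacking and Keel \cite[\S 6]{GHK} extended Speyer's argument to certain matrices $B$ of rank two, with principal or very general coefficients. They suggested that most upper cluster algebras are infinitely generated, and Corollary~\ref{cor}(3) is a precise form of this. Matherne and Muller~\cite{MM} found presentations in several rank three cases, including the coefficient-free one with all $|b_{ij}|$ equal. Their extra generator for that case is the prototype of our $M$.

Sufficient conditions for finite generation in terms of tropical properness go back to \cite[\S 8]{GHKK}. Fei \cite[\S 2]{Fei} proves finite generation, in the setting of Laurent phenomenon algebras, when some element has a \emph{vertex} of its Newton polytope which is negative in all mutable coordinates. Lemma~\ref{sufficient} allows any monomial in place of a vertex. We know of no earlier converse to such a condition. Canonical singularities were known in the locally acyclic case~\cite{BMRS}. Enwright, Francone, Moraga and Spink~\cite{EFMS} construct Fano compactifications under a klt hypothesis, which Theorem~\ref{main} shows to be automatic for finitely generated upper cluster algebras of full rank.

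\textbf{Remark:} We have not proved that (b) implies (a) over $\ZZ$ or in positive characteristic. Nor do we have an unconditional criterion for non-generic coefficients when $n \geq 4$. Lemmas~\ref{positive} and~\ref{normalization} show that (a) does not imply (b) without genericity.

There is, however, a conditional criterion. If $\cU$ is finitely generated, then $\sigma$ is polyhedral. So Lemma~\ref{sufficient} proves the following: \emph{if the log canonical rings appearing in that lemma are always finitely generated, then, for all geometric data, $\cU$ is finitely generated if and only if $\sigma$ is polyhedral.} The hypothesis follows from the existence of good minimal models for log canonical pairs. The central part of that conjecture, log abundance, has recently been announced in~\cite{OpenAI}. Nothing in this note relies on that preprint.

\end{document}
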